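\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal{H}^{N-1}}
\newcommand{\dO}{{\partial\Omega}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Existence and Regularity of Liquid Drops with Line Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
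\maketitle

\begin{abstract}
Gibbs's theory of line tension adds to the capillary energy of a drop $\tau$ times the length of its contact line. Alberti, Bouchitt\'e and Seppecher observed that the resulting energy is not lower semicontinuous. Its relaxation, like the limit energies of first- and second-order phase-field models, places the tension on a second line, which may separate from the contact line. We prove that Gibbs's problem nevertheless has minimizers, in every smooth container of dimension $3\le N\le 8$, when $\tau$ is small. They are smooth near the wall and satisfy the modified Young law $\cos\theta=\cos\theta_Y-\tau\kappa$. For large $\tau$ existence can fail, but the relaxed minimizers remain regular at the wall and obey the same law. For the limit energies of the phase-field models we prove an $\eps$-regularity theorem with estimates of all orders that are uniform in $\tau$. In dimensions three and four it implies that the two lines coincide for small $\tau$, and that the drops converge smoothly, along subsequences, to classical drops with shortest contact line.

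\paragraph{Keywords} line tension, capillarity, relaxation, boundary regularity, Young's law

\paragraph{AMS subject classification} 49Q20, 49Q05, 49J45, 35R35, 76B45
\end{abstract}

\section{Introduction}

The subject of this paper is the minimization, among sets $E\subset\Omega$ with $|E|=v$, of Gibbs's energy
\begin{equation}\label{eq:G}
\mathcal G_\tau(E):=\mathcal J(E)+\tau\Per_\dO(TE),\qquad
\mathcal J(E):=\Per_\Omega(E)-\beta\,\Hn(TE)+\int_E g\,dx .
\end{equation}
Throughout, $\Omega\subset\R^N$, $N\ge3$, is a bounded connected open set of class $C^\infty$, and $0<v<|\Omega|$, $g\in C^\infty(\overline\Omega)$ and $\beta=\cos\theta_Y\in(-1,1)$ are fixed. The set $TE\subset\dO$ is the trace of $E$, that is, the wetted part of the wall. Its relative boundary is the \emph{contact line}, and $\tau>0$ is the line tension \cite{Gibbs}. The \emph{interface} of $E$ is the closure of $\Omega\cap\partial^*E$.

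A smooth minimizer satisfies, for some constant $\lambda$,
\begin{equation}\label{eq:EL}
H+g=\lambda\ \text{ on the interface},\qquad \cos\theta=\beta-\tau\kappa\ \text{ on the contact line}.
\end{equation}
Here $H$ is the mean curvature of the interface, $\theta$ is the contact angle inside the liquid, and $\kappa$ is the mean curvature of the contact line in $\dO$. Both curvatures are divergences of outer unit normals. The second equation is the modified Young law \cite{BN,Widom}, on which measurements of line tension are based.

It is known that the direct method does not apply to \eqref{eq:G}. Alberti, Bouchitt\'e and Seppecher \cite{ABS} (see also \cite{Sep}) pointed out that a film of vanishing thickness can displace the contact line, so that $\mathcal G_\tau$ is not lower semicontinuous for any $\tau>0$. They were led to energies that depend on a second unknown, a wall phase $F\subset\dO$:
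\begin{equation}\label{eq:Phi}
\Phi_\tau(E,F):=\mathcal J(E)+p\,\Hn(TE\setminus F)+q\,\Hn(F\setminus TE)+\tau\Per_\dO(F).
\end{equation}
We fix constants $p,q$ with
\begin{equation}\label{eq:pq}
0<p\le1+\beta,\qquad 0<q\le 1-\beta .
\end{equation}
The tension now acts on the \emph{dividing line} $\Gamma:=\partial F$, the support of the perimeter measure of $F$. It need not be the contact line. The relaxation of $\mathcal G_\tau$ corresponds to $p=1+\beta$ and $q=1-\beta$, which we call the \emph{Gibbs case}. In all cases
\begin{equation}\label{eq:PhiG}
\Phi_\tau(E,TE)=\mathcal G_\tau(E).
\end{equation}

Energies of the form \eqref{eq:Phi} are also what phase-field models produce. The $\Gamma$-limit of the first-order model in \cite{ABS}, and both the upper and the lower bound of Galv\~ao-Sousa \cite{GS} for the second-order model, consist of three terms. They are a surface tension $m$, a wall energy $\sigma_{ij}$ for bulk phase $i\in\{0,1\}$ over wall phase $j\in\{0,1\}$, and a tension $c$ on the dividing line. Dividing by $m$ and dropping a constant gives \eqref{eq:Phi}, with
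\[
\beta=\frac{\sigma_{00}-\sigma_{11}}m,\qquad p=\frac{\sigma_{10}-\sigma_{11}}m,\qquad q=\frac{\sigma_{01}-\sigma_{00}}m,\qquad \tau=\frac cm .
\]
The upper bounds in \eqref{eq:pq} hold because a wall profile followed by a bulk profile is a wall profile. The lower bounds say that each bulk phase prefers its own wall phase. (If both prefer the same one, minimizers have no dividing line.)

These results do not say whether Gibbs's problem has a solution, whether the phase-field models lead to it, or whether minimizers satisfy \eqref{eq:EL}. We answer these questions. To see the scales involved, consider a ball of radius $r$ centered on the contact line. The surface terms are of order $r^{N-1}$ and the line term is of order $\tau r^{N-2}$, so $\tau$ is a length. For $r\gg\tau$ one expects classical capillarity, and for $r\ll\tau$ a Plateau problem with a straight edge. In real liquids $\tau$ is microscopic, so the regime of interest is that of small $\tau$. Minimizers are always understood under the constraint $|E|=v$.

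\begin{thm}[Existence]\label{thm:exist}
Let $3\le N\le8$. There is $\tau_0=\tau_0(\Omega,g,\beta,v)>0$ such that $\mathcal G_\tau$ has a minimizer for every $\tau\in(0,\tau_0)$. In a neighborhood of $\dO$, the interface of every minimizer is a $C^\infty$ embedded hypersurface whose boundary is the contact line. It meets $\dO$ only along that line, with $0<\theta<\pi$, and \eqref{eq:EL} holds.
\end{thm}

The smallness of $\tau$ cannot be dropped, even for convex containers in $\R^3$, and the dimension $8$ is the natural limit for smoothness (Remark \ref{rem:sharp}). For arbitrary $\tau$ we have the following.

\begin{thm}[Arbitrary line tension]\label{thm:all}
Let $3\le N\le8$ and $\tau>0$, and let $(E,F)$ minimize $\Phi_\tau$ in the Gibbs case. Let $\Sigma$ be the interface together with the films, that is, the support of the restriction of $\Hn$ to $(\Omega\cap\partial^*E)\cup(TE\triangle F)$. For some $\gamma\in(0,1)$, in a neighborhood of $\dO$ the set $\Sigma$ is a $C^{1,\gamma}$ embedded hypersurface with boundary $\Gamma$. Moreover $\Gamma$ is of class $C^{2,\gamma}$, and the angle $\theta\in[0,\pi]$ between $\Sigma$ and $F$ satisfies $\cos\theta=\beta-\tau\kappa$ at every point of $\Gamma$, where $\kappa$ is the mean curvature of $\Gamma$ in $\dO$.
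\end{thm}

These two theorems give only $|\kappa|\le 2/\tau$. To regard $\tau\kappa$ as a small correction to Young's law one needs estimates that do not degenerate with $\tau$. We obtain them in all dimensions and for all $p,q$.

Let $E_0$ minimize $\mathcal J$. We call $x\in\dO$ \emph{regular} for $E_0$ if near $x$ the interface of $E_0$ is either empty or a $C^1$ hypersurface with boundary in $\dO$, meeting $\dO$ at the angle $\theta_Y$. By the work of Taylor \cite{Taylor}, De Philippis and Maggi \cite{DPM}, and Chodosh, Edelen and Li \cite{CEL}, all points of $\dO$ are regular if $N\le4$. In general the remaining points form a closed set of dimension at most $N-5$.

\begin{thm}[Uniform regularity]\label{thm:unif}
Let $N\ge3$, assume \eqref{eq:pq}, let $\tau_j\to0^+$, and let $(E_j,F_j)$ minimize $\Phi_{\tau_j}$. Up to a subsequence, $E_j$ converges in $L^1$ to a minimizer $E_0$ of $\mathcal J$. Every regular point for $E_0$ has a neighborhood in which, for large $j$,
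\begin{enumerate}
\item[(i)] $TE_j=F_j$;
\item[(ii)] the interface of $E_j$ is smooth up to the wall and satisfies \eqref{eq:EL};
\item[(iii)] these interfaces converge to that of $E_0$ in $C^k$, up to the wall, for every $k$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Assume \eqref{eq:pq}. Let $N\in\{3,4\}$ or, more generally, suppose that all points of $\dO$ are regular for all minimizers of $\mathcal J$. There are $\tau_1,C>0$ such that for $0<\tau<\tau_1$ the minimizers of $\Phi_\tau$ are exactly the pairs $(E,TE)$ with $E$ a minimizer of $\mathcal G_\tau$. They satisfy \eqref{eq:EL} with $|\kappa|\le C$. Moreover
\[
\min\mathcal G_\tau=\min\mathcal J+\tau\ell+o(\tau),\qquad \ell:=\min\{\Per_\dO(TE):E\text{ minimizes }\mathcal J\},
\]
and every limit of minimizers of $\mathcal G_\tau$ as $\tau\to0^+$ attains $\ell$.
\end{cor}

Thus, in physical space and for small line tension, minimizing the limit energies of \cite{ABS,GS} is the same as solving Gibbs's problem. This does not depend on the exact value of the line constant in \cite{GS}, which we do not study.

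We know of no earlier existence theorem for \eqref{eq:G} in a general container, and of no regularity theory for \eqref{eq:Phi}. Equilibrium conditions and the separation of the two lines are discussed for smooth configurations in \cite{ABS,Sep}, and spherical caps on a plane in \cite{Widom,AGM}. The closest regularity results are those of Morgan \cite{Morgan1,Morgan2} on surfaces and clusters that minimize area plus the length of their singular curves, with a fixed weight, and of De Philippis, Fusco and Morini \cite{DFM} on drops whose wetted region is confined by a fixed curve.

The main difficulty is that the boundary condition changes type at the scale $\tau$, while the two lines are not known to coincide. In the Gibbs case the interface and the films together almost minimize area among surfaces spanning $\Gamma$. After a blow-up at scale $\tau$, the maximum principle spreads any film over a whole component of the wall minus $\Gamma$, and minimality would force this component to grow exponentially. For general $p,q$ we show instead that the \emph{pair} $(E,F)$ is a viscosity solution of \eqref{eq:EL}. This gives an improvement of flatness, in the manner of Savin \cite{Savin} and De Silva \cite{DeSilva}. As in the method of Avellaneda and Lin \cite{AL}, we iterate it down to the microscopic scale. There a barrier pins the contact line to the dividing line.

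Section \ref{sec:pre} collects the tools. Theorems \ref{thm:exist} and \ref{thm:all} are proved in Section \ref{sec:gibbs}. Section \ref{sec:flat} treats flat minimizers above and at the scale $\tau$. In Section \ref{sec:limit} we combine the two scales and prove Theorem \ref{thm:unif} and Corollary \ref{cor:main}. We leave open the existence problem for $N\ge9$ without the hypothesis of Corollary \ref{cor:main}, and the regularity for large $\tau$ outside the Gibbs case.

\section{Preliminaries}\label{sec:pre}

We write $\nn$ for the inner unit normal of $\dO$ and set $n:=N-1$. For $\xi=(\xi',\xi_n)\in\R^n$ we put $B_r^+:=\{|\xi|<r,\ \xi_n\ge0\}$ and $B_r':=B_r^+\cap\{\xi_n=0\}$. Sets are identified up to null sets. Constants $c,C>0$ may depend on $\Omega,g,v,\beta,p,q$, but never on $\tau$ or on the minimizer.

\subsection{Regularity of almost minimal surfaces}

A set $E$ is a $\Lambda$-minimizer in an open set $U$ if $\Per(E;U)\le\Per(E';U)+\Lambda|E\triangle E'|$ whenever $E\triangle E'\Subset U$.

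\begin{prop}[\cite{Tam,Maggi}]\label{prop:DG}
There is $\bar\eps>0$ with the following property. Let $E$ be a $\Lambda$-minimizer in $B_r\subset\R^d$ which, in $B_r$, contains $\{x_d<-\eps r\}$ and misses $\{x_d>\eps r\}$. If $\eps+\Lambda r\le\bar\eps$, then in $B_{r/2}$ it is the subgraph of a function $u$ with
\[
\|\nabla u\|_\infty+r^{1/2}[\nabla u]_{1/2}\le C(\eps+\Lambda r).
\]
If $d\le7$, the boundaries of $\Lambda$-minimizers are $C^{1,1/2}$ hypersurfaces, and $L^1_{\rm loc}$ convergence of $\Lambda$-minimizers implies $C^1_{\rm loc}$ convergence of their boundaries, with locally uniform $C^{1,1/2}$ bounds.
\end{prop}

The linear dependence on $\eps+\Lambda r$ follows from \cite[Theorem 8.32]{GT}, since the graph has mean curvature at most $\Lambda$ in absolute value. We also use the proposition in local charts of $\dO$, where $\Lambda$ is replaced by $\Lambda+C$.

The next statement is the sequential form of Allard's interior and boundary theorems, the latter in Bourni's version for $C^{1,\alpha}$ boundaries.

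\begin{prop}[\cite{All1,All2,Bourni}]\label{prop:Allard}
There is $\gamma\in(0,\frac12)$ with the following property. Let $\Gamma_j$ be $(N-2)$-dimensional submanifolds, possibly empty, of an open subset of $\R^N$, converging in $C^1$ to $\Gamma$ with uniform $C^{1,1/2}$ bounds. Let $V_j$ be integral $(N-1)$-varifolds with $\Gamma_j\subset\spt V_j$ and $\|V_j\|\rightharpoonup\mu$. Suppose that $|\delta V_j(X)|\le C\int|X|\,d\|V_j\|$ for all $X\in C^1_c$ vanishing on $\Gamma_j$. If $\mu$ has density $\frac12$ at $x\in\Gamma$, or density $1$ at $x\notin\Gamma$, then in a fixed neighborhood of $x$, for large $j$, $\spt V_j$ is a $C^{1,\gamma}$ graph with boundary $\Gamma_j$, with bounds independent of $j$.
\end{prop}

\begin{prop}[{\cite[Theorem 11.1]{HS}}]\label{prop:HS}
Let $S$ be an area-minimizing $(N-1)$-current in $\R^N$ whose boundary is a $C^{1,1/2}$ submanifold $\Gamma$ with multiplicity one. Near each point of $\Gamma$, either $S$ is a $C^1$ hypersurface with boundary $\Gamma$ and multiplicity one, or $S$ is carried by a hypersurface through $\Gamma$ with multiplicities $k\ge2$ and $k-1$ on the two sides.
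\end{prop}

\subsection{Removal of the volume constraint}

Set $\mathcal E_\tau(E,F):=\Phi_\tau(E,F)-\int_Eg$. The energy per unit area of the wall is
\begin{equation}\label{eq:wall}
-\beta\ \text{ on }TE\cap F,\qquad p-\beta\ \text{ on }TE\setminus F,\qquad q\ \text{ on }F\setminus TE,\qquad 0\ \text{ elsewhere}.
\end{equation}
Replacing $E$ and $F$ by their complements gives a problem of the same form, with $(\beta,p,q,g)$ replaced by $(-\beta,q,p,-g)$. We refer to this as \emph{symmetry}. The next lemma uses the penalization argument of \cite{EF}.

\begin{lem}\label{lem:pen}
$\Phi_\tau$ has a minimizer for every $\tau>0$. There is $\Lambda_0$, independent of $\tau$, such that every minimizer $(E,F)$ also minimizes $\Phi_\tau+\Lambda_0\big||E|-v\big|$ among all pairs. Hence, with $\Lambda:=\Lambda_0+\sup|g|$,
\begin{equation}\label{eq:min}
\mathcal E_\tau(E,F)\le\mathcal E_\tau(E',F')+\Lambda|E\triangle E'|\qquad\text{for all pairs }(E',F').
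\end{equation}
Moreover, for some $\lambda\in[-\Lambda_0,\Lambda_0]$, the pair is stationary for $\Phi_\tau-\lambda|E|$ under the flows of vector fields tangent to $\dO$.
\end{lem}

\begin{proof}
By \eqref{eq:pq} and \eqref{eq:wall}, changing $TE$ with $F$ fixed changes the wall density by at most $1$. If $E_j\to E$ in $L^1$, then $\liminf_j\big(\Per_\Omega(E_j)-\Hn(TE_j\triangle TE)\big)\ge\Per_\Omega(E)$; see \cite{Modica}. So $\Phi_\tau$ is lower semicontinuous in $L^1\times L^1$, and both the constrained and the penalized problems have minimizers. Comparison with a fixed pair $(E_1,\emptyset)$, $|E_1|=v$, bounds their energies and $\Per_\Omega(E)$ independently of $\tau$ and $\Lambda_0$.

Suppose that, for some $\tau_j$ and penalties $\Lambda_j\to\infty$, there are penalized minimizers with $|E_j|\ne v$. A subsequence of $E_j$ converges to a set $E$ with $|E|=v$. As $\Omega$ is connected, there is $X\in C_c^\infty(\Omega;\R^N)$ with $\int_E\dv X=1$. For large $j$, flowing $E_j$ along $X$ for a time $O(||E_j|-v|)$ restores the volume. This leaves the wall terms unchanged and costs at most $C||E_j|-v|$, which contradicts minimality when $\Lambda_j>C$. So for large $\Lambda_0$ the penalized and constrained minima agree.

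Finally, the first variations along tangent fields satisfy $|\delta\Phi_\tau(X)|\le\Lambda_0|\int_E\dv X|$. Both are linear in $X$, which gives $\lambda$.
\end{proof}

In particular, $E$ is a $\Lambda$-minimizer in $\Omega$, and $F$ is a $(2/\tau)$-minimizer in $\dO$. A dilation by the factor $1/r$ replaces $(\tau,\Lambda)$ in \eqref{eq:min} by $(\tau/r,\Lambda r)$.

\subsection{Density estimates}

We treat each bulk phase together with its wall phase. Let $K^1$ be the closed set of points $x\in\overline\Omega$ such that $|E\cap B_s(x)|+\Hn(F\cap B_s(x))>0$ for all $s>0$. Define $K^0$ in the same way from $\Omega\setminus E$ and $\dO\setminus F$, and let $K:=K^0\cap K^1$. Then $K^0\cup K^1=\overline\Omega$, and $K$ contains the interface and $\Gamma$.

\begin{lem}\label{lem:dens}
There are $c,s_0>0$ such that, for every minimizer and every $x\in K^1$,
\[
|E\cap B_s(x)|+\tau\,\Hn(F\cap B_s(x))\ge c\,s^N\qquad\text{for }0<s<s_0 .
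\]
\end{lem}

\begin{proof}
Write $B_s=B_s(x)$, and set $m(s):=|E\cap B_s|$, $f(s):=\Hn(F\cap B_s)$, $w:=\Hn(TE\cap B_s)$ and $P:=\Per_\Omega(E\cap B_s)$. Use \eqref{eq:min} with $(E\setminus B_s,F\setminus B_s)$. By the coarea formula, for a.e.\ $s$,
\[
P-\beta w+q\,\Hn\big((F\setminus TE)\cap B_s\big)+\tau\Per_\dO(F\cap B_s)\le2m'+2\tau f'+\Lambda m .
\]
The divergence theorem, applied to an extension of $\nn$ of length at most one, gives $w\le P+Cm$. Hence $P-\beta w\ge c(P+w)-Cm$. Also $f\le w+\Hn((F\setminus TE)\cap B_s)$. We now use the isoperimetric inequalities in $\R^N$ and for small subsets of $\dO$, and absorb the terms $Cm\le Cs\,m^{(N-1)/N}$. For $s<s_0$ we get
\[
c\Big(m^{\frac{N-1}N}+f+\tau f^{\frac{N-2}{N-1}}\Big)\le m'+\tau f' .
\]
By Young's inequality,
\[
(\tau f)^{\frac{N-1}N}=f^{\frac1N}\Big(\tau f^{\frac{N-2}{N-1}}\Big)^{\frac{N-1}N}\le f+\tau f^{\frac{N-2}{N-1}} .
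\]
So the positive nondecreasing function $U:=m+\tau f$ satisfies $U'\ge cU^{(N-1)/N}$. Integration gives the claim.
\end{proof}

\subsection{A uniform Schauder estimate}

The linearization of \eqref{eq:EL} is a Venttsel problem; see \cite{LT} for its Schauder theory. We need a constant that does not depend on the weight of the boundary operator.

\begin{lem}\label{lem:schauder}
Let $0<\alpha<1$ and $t\in[0,1]$. Let $A$ on $B_1^+$ and $A'$ on $B_1'$ be symmetric, uniformly elliptic matrices of class $C^\alpha$. Suppose that $w\in C^{1,\alpha}(B_1^+)$ satisfies
\begin{equation}\label{eq:lin}
\int_{B_1^+}(A\nabla w+f)\cdot\nabla\phi+t\int_{B_1'}(A'\nabla'w+f')\cdot\nabla'\phi=0
\end{equation}
for all $C^1$ functions $\phi$ vanishing near $\{|\xi|=1\}$. Then
\[
\|w\|_{C^{1,\alpha}(B_{1/2}^+)}\le C\big(\|w\|_\infty+\|f\|_{C^\alpha}+\|f'\|_{C^\alpha}\big),
\]
where $C$ depends only on $n$, $\alpha$, and the ellipticity and $C^\alpha$ norms of $A,A'$.
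\end{lem}

\begin{proof}
\step{1} Assume that $A,A'$ are constant, that $w$ has compact support, and that \eqref{eq:lin} holds in the whole half-space. We claim that
\begin{equation}\label{eq:model}
[\nabla w]_\alpha\le C\big([f]_\alpha+[f']_\alpha\big).
\end{equation}
Let $\psi$ be the trace of $w$, let $w_1$ be its bounded $A$-harmonic extension, and let $w_0:=w-w_1$. The Schauder estimates for the Dirichlet problem give $[\nabla w_0]_\alpha\le C[f]_\alpha$ and $[\nabla w_1]_\alpha\le C[\nabla'\psi]_\alpha$. So the boundary flux $h:=(A\nabla w_0+f)\cdot e_n$ satisfies $[h]_\alpha\le C[f]_\alpha$.

The Dirichlet-to-Neumann operator of $A$ has the symbol
\[
a(\zeta)=\Big(A_{nn}\sum_{i,j<n}A_{ij}\zeta_i\zeta_j-\big(\sum_{i<n}A_{in}\zeta_i\big)^2\Big)^{1/2}\ge c|\zeta| .
\]
Equation \eqref{eq:lin} therefore gives, for $\zeta\neq0$,
\[
\widehat{\nabla'\psi}=\frac{i\zeta}{a(\zeta)+tA'\zeta\cdot\zeta}\,\widehat h-\frac{t\,\zeta\otimes\zeta}{a(\zeta)+tA'\zeta\cdot\zeta}\,\widehat{f'} .
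\]
The $k$-th derivatives of both multipliers are bounded by $C_k|\zeta|^{-k}$, uniformly in $t$. Such multipliers are bounded on the homogeneous H\"older space \cite[Chapter 2]{BCD}. This proves \eqref{eq:model}.

\step{2} In general, multiply $w$ by a cutoff supported in a small ball and freeze $A,A'$ at its center. The oscillation of the coefficients gives terms that are absorbed in the left side of \eqref{eq:model}. The cutoff also produces terms $\int f_0\phi+t\int f_0'\phi$, where $f_0,f_0'$ have compact support and are bounded by $C(\|w\|_{C^1}+\|f\|_\infty+\|f'\|_\infty)$. We write them in the form \eqref{eq:lin} by means of the Newtonian potentials of the even extension of $f_0$ in $\R^n$ and of $f_0'$ in $\R^{n-1}$. This proves the estimate with $\|w\|_{C^1}$ in place of $\|w\|_\infty$. The usual interpolation argument \cite[Section 6.1]{GT} completes the proof.
\end{proof}

\section{The Gibbs case}\label{sec:gibbs}

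In this section $3\le N\le8$, $p=1+\beta$ and $q=1-\beta$. Orient $\dO$ as the boundary of $\Omega$, and associate with $(E,F)$ the current
\[
S:=\partial\cur E-\cur F .
\]
It has multiplicity one, support $\Sigma$, and boundary $-\partial\cur F$. Its mass is $\Mass(S)=\Per_\Omega(E)+\Hn(TE\triangle F)$, so that
\begin{equation}\label{eq:mass}
\mathcal E_\tau(E,F)=\Mass(S)-\beta\,\Hn(F)+\tau\Per_\dO(F).
\end{equation}

\subsection{Blow-up at the wall}

\begin{lem}\label{lem:current}
Let $(E,F)$ be a minimizer. For every integral $N$-current $Z$ supported in a fixed small neighborhood of $\overline\Omega$,
\begin{equation}\label{eq:almost}
\Mass(S)\le\int\big(1+C\dist(x,\Omega)\big)\,d\|S+\partial Z\|+\Lambda\Mass(Z).
\end{equation}
Moreover $|\delta S(X)|\le C\int|X|\,d\|S\|$ for every $X\in C^1_c(\R^N;\R^N)$ vanishing on $\Gamma$.
\end{lem}

\begin{proof}
The nearest point retraction $\pi$ onto $\overline\Omega$ has tangential Jacobians at most $1+C\dist(x,\Omega)$. We have $\pi_\#(S+\partial Z)=\partial\cur f-\cur F$, where $f\in BV(\Omega;\mathbb Z)$ is $\chi_E$ plus the multiplicity of $Z$. The mass of this current is $|Df|(\Omega)+\int_\dO|Tf-\chi_F|$. It does not increase if $f$ is truncated to $\chi_{E'}$, where $E':=\{f\ge1\}$. Since $|E\triangle E'|\le\Mass(Z)$, inequality \eqref{eq:almost} follows from \eqref{eq:min} applied to $(E',F)$.

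If $X$ vanishes on $\Gamma$, the homotopy formula gives $(\mathrm{id}+tX)_\#S=S+\partial Z_t$, with $\Mass(Z_t)\le(|t|+o(t))\int|X|\,d\|S\|$. Insert $Z_t$ in \eqref{eq:almost} and let $t\to0^\pm$.
\end{proof}

\begin{lem}\label{lem:blow}
Let $(E_j,F_j)$ minimize $\Phi_{\tau_j}$, let $x_j\in\dO$, and let $r_j\to0$ with $r_j\le\tau_j$. Translate $x_j$ to the origin, dilate by $1/r_j$, and rotate so that the containers converge to the half-space $\R^N_+$, with wall $\Pi$. Keep the same notation for the rescaled objects. Then, up to a subsequence:
\begin{enumerate}
\item[(i)] $E_j\to E\subset\R^N_+$ and $F_j\to F\subset\Pi$ in $L^1_{\rm loc}$, and $\Gamma_j\to\Gamma=\partial F$ in $C^1_{\rm loc}$;
\item[(ii)] $S:=\partial\cur E-\cur F$ is area-minimizing, $\|S_j\|\rightharpoonup\|S\|$, and $\Sigma_j\to\Sigma:=\spt S$ locally in the Hausdorff sense;
\item[(iii)] near each point of $\Sigma\cap\Pi$, the sets $\Sigma$ and, for large $j$, $\Sigma_j$ are $C^{1,\gamma}$ hypersurfaces with boundaries $\Gamma$ and $\Gamma_j$, with uniform bounds, and $\Sigma_j\to\Sigma$ in $C^1$.
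\end{enumerate}
\end{lem}

\begin{proof}
Before rescaling, comparison with $(E_j\setminus B_r,F_j)$ gives $\|S_j\|(B_r)\le Cr^{N-1}$. After rescaling, $F_j$ is a $2$-minimizer in a manifold of dimension $N-1\le7$. So (i) follows from compactness in $BV$ and Proposition \ref{prop:DG}.

After rescaling, the constants $C$ and $\Lambda$ in \eqref{eq:almost} are multiplied by $r_j$. The proof of the compactness theorem for minimizing currents \cite[Theorem 34.5]{Simon} therefore applies, with errors that tend to zero. It shows that $S$ is area-minimizing and that $\|S_j\|\rightharpoonup\|S\|$. The supports converge by the monotonicity formula away from $\Gamma$, and because $\Gamma\subset\Sigma$.

The current $S$ has multiplicity one. By Proposition \ref{prop:HS} its density on $\Gamma$ is $\frac12$. At a point of $(\Sigma\cap\Pi)\setminus\Gamma$, a tangent cone of $S$ is a stationary cone in a half-space, so it is supported in $\Pi$. It is again of the form $\partial\cur{E'}-\cur{F'}$, so it has multiplicity one and the density is $1$. Now (iii) follows from Lemma \ref{lem:current} and Proposition \ref{prop:Allard}.
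\end{proof}

\subsection{Arbitrary line tension}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Apply Lemma \ref{lem:blow} to a fixed minimizer and a fixed point $x\in\Sigma\cap\dO$. By (ii) the origin lies in the support of the limit. By (iii), near $x$ the set $\Sigma$ is a $C^{1,\gamma}$ hypersurface with boundary $\Gamma$.

Let $\nu_F$ be the outer normal of $F$ in $\dO$. Since $\Sigma\subset\overline\Omega$, its outer conormal along $\Gamma$ is $\eta=\cos\theta\,\nu_F-\sin\theta\,\nn$, with $\theta\in C^\gamma(\Gamma;[0,\pi])$.

Let $X$ be a smooth field tangent to $\dO$. Let $\zeta_\delta$ be a cutoff that equals $1$ near $\Gamma$, vanishes at distance greater than $\delta$ from $\Gamma$, and satisfies $|\nabla\zeta_\delta|\le C/\delta$. We use the stationarity in Lemma \ref{lem:pen} with the field $\zeta_\delta X$ and let $\delta\to0$. The volume terms tend to zero. As $\Sigma$ is a $C^1$ manifold with boundary, $\int_\Sigma\dv_\Sigma(\zeta_\delta X)\to\int_\Gamma X\cdot\eta$. By \eqref{eq:mass},
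\[
\int_\Gamma(\cos\theta-\beta)\,X\cdot\nu_F+\tau\int_\Gamma\dv_\Gamma X=0 .
\]
Thus $\Gamma$ has weak mean curvature $(\beta-\cos\theta)/\tau\in C^\gamma$. By Schauder theory it is of class $C^{2,\gamma}$, and the equation holds pointwise.
\end{proof}

\subsection{Small line tension}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We claim that, for small $\tau$, every minimizer of $\Phi_\tau$ satisfies
\begin{equation}\label{eq:nofilm}
\Sigma\cap\dO=\Gamma\qquad\text{and}\qquad 0<\theta<\pi\ \text{ on }\Gamma .
\end{equation}
Otherwise there are $\tau_j\to0$, minimizers $(E_j,F_j)$, and points $x_j\in\Sigma_j\cap\dO$ such that either $x_j\notin\Gamma_j$ or $\theta_j(x_j)\in\{0,\pi\}$. Apply Lemma \ref{lem:blow} with $r_j=\tau_j$. The limit satisfies $0\in\Sigma$. The rescaled dividing lines have curvature $\beta-\cos\theta_j$, which is locally bounded in $C^\gamma$ by (iii). So the limit $\Gamma$ is of class $C^{2,\gamma}$.

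\step{1} \emph{$\Sigma$ contains a connected component $D$ of $\Pi\setminus\Gamma$.}
Near a point of $(\Sigma\cap\Pi)\setminus\Gamma$, the surface $\Sigma$ is the graph over $\Pi$ of a nonnegative solution of the minimal surface equation. By the strong maximum principle this solution vanishes. So $(\Sigma\cap\Pi)\setminus\Gamma$ is open and closed in $\Pi\setminus\Gamma$, and we only have to show that it is not empty.

This is clear if $0\notin\Gamma$, so let $0\in\Gamma$. If $\Sigma$ were transversal to $\Pi$ at $0$, the $C^1$ convergence would give \eqref{eq:nofilm} for $\Sigma_j$ near the origin, contrary to the choice of $x_j$. So near $0$ the surface $\Sigma$ is the graph, over one side of $\Gamma$, of a nonnegative solution $u$ with $u(0)=0$ and $\nabla u(0)=0$. By Hopf's lemma $u\equiv0$ near $0$.

\step{2} \emph{Removal of the film.}
By symmetry we may assume that $D\subset F$. Since $D\subset\Sigma$, the set $TE\cap D$ is null. Fix $R>0$ and let $F':=F\setminus(D\cap B_R)$.

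Flatten the rescaled walls by diffeomorphisms that tend smoothly to the identity. For a.e.\ $\rho>R$, along a subsequence, the traces of $E_j$ and $F_j$ on $\partial B_\rho$ converge in $L^1$ to those of $E$ and $F$. Use in \eqref{eq:min} the pair that equals $(E,F')$ in $B_\rho$ and $(E_j,F_j)$ outside. The cost of gluing and the volume term tend to zero, and the three terms of \eqref{eq:mass} are lower semicontinuous in $B_\rho$. So, with line tension $1$, the energy of $(E,F)$ in $B_\rho$ is at most that of $(E,F')$.

Let $f(R):=\Hn(D\cap B_R)$. Passing from $F$ to $F'$ lowers both the mass of $S$ and the area of $F$ by $f(R)$. Since $\partial F'\subset\Gamma\cup(D\cap\partial B_R)$, it raises the perimeter by at most $f'(R)$, for a.e.\ $R$. Therefore
\[
(1-\beta)f(R)\le f'(R)\qquad\text{for a.e. }R>0 .
\]
So $f$ grows exponentially. This contradicts $f(R)\le CR^{N-1}$ and proves \eqref{eq:nofilm}.

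\step{3} \emph{Conclusion.}
By \eqref{eq:nofilm}, every minimizer of $\Phi_\tau$ has $TE=F$. By \eqref{eq:PhiG}, $E$ then minimizes $\mathcal G_\tau$ and the two minima agree. Hence every minimizer $E$ of $\mathcal G_\tau$ gives a minimizer $(E,TE)$ of $\Phi_\tau$, to which \eqref{eq:nofilm} and Theorem \ref{thm:all} apply.

Near the wall, $\Sigma\setminus\Gamma$ lies in $\Omega$ and solves $H+g=\lambda$. If $\Gamma$ is $C^{k,\gamma}$, $k\ge2$, the Schauder theory for the Dirichlet problem shows that $\Sigma$ is $C^{k,\gamma}$ up to $\Gamma$. Then $\kappa=(\beta-\cos\theta)/\tau$ is $C^{k-1,\gamma}$, and $\Gamma$ is $C^{k+1,\gamma}$. Smoothness follows by induction.
\end{proof}

\begin{rem}\label{rem:sharp}
(a) \emph{For large $\tau$ there may be no minimizer.} Let $N=3$, $\beta=0$, $g=0$ and $v=|\Omega|/2$. Let $\Omega$ be smooth and convex, with inradius $h$ and $\mathcal H^2(\dO)<3v/h$; a thin rounded disk has this property. Write $P$ for the perimeter in $\R^3$. Approximation by sets compactly contained in $\Omega$ gives $\inf\mathcal G_\tau\le P(E')$ for all $E'\subset\Omega$ of volume $v$.

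Suppose that $E$ minimizes $\mathcal G_\tau$. By symmetry we may assume that $TE$ covers at most half of $\dO$. For large $\tau$ the isoperimetric inequality on $\dO$ gives $\mathcal G_\tau(E)>P(E)$ unless $TE$ is null. So $TE$ is null, and $E$ minimizes $P$ among subsets of $\Omega$ of volume $v$. Then $\partial E$ is $C^{1,1}$ by \cite{SZ} and has constant mean curvature almost everywhere, so it is smooth. By Alexandrov's theorem $E$ is a disjoint union of balls, whence $P(E)\ge3v/h$. But the intersection of $\Omega$ with a suitable half-space has volume $v$ and perimeter at most $\mathcal H^2(\dO)$, a contradiction.

(b) \emph{Smoothness fails locally for $N=9$.} Let $C\subset\R^8$ be one side of the Simons cone, which minimizes perimeter \cite{BDG}. In $\R^8\times(0,\infty)$, with $\beta=0$ and $g=0$, the pair $E=C\times(0,\infty)$, $F=C$ minimizes each term of $\Phi_\tau$ separately under compact perturbations. Its contact line is singular, whatever the value of $\tau$.
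\end{rem}

\section{Two auxiliary results for flat minimizers}\label{sec:flat}

From now on $N\ge3$, the constants $p,q$ satisfy \eqref{eq:pq}, and $(E,F)$ minimizes $\Phi_\tau$.

\begin{defi}
Let $x\in\dO$ and let $\nu$ be a unit vector with $\nu\cdot\nn(x)=\beta$. The pair is \emph{$\eps$-flat in $B_r(x)$ in the direction $\nu$} if
\[
K^1\cap B_r(x)\subset\{y:(y-x)\cdot\nu\le\eps r\},\qquad K^0\cap B_r(x)\subset\{y:(y-x)\cdot\nu\ge-\eps r\}.
\]
\end{defi}

Given such $x$ and $\nu$, write $\nu=\beta\,\nn(x)+\sin\theta_Y\,e$, where $e$ is a unit vector tangent to $\dO$ at $x$. Set $e_n:=\sin\theta_Y\,\nn(x)-\beta e$, and complete to an orthonormal basis $e_1,\dots,e_n,\nu$. Then
\begin{equation}\label{eq:frame}
\nn(x)=\beta\nu+\sin\theta_Y\,e_n .
\end{equation}

\subsection{Comparison with smooth sets}

We use a standard calibration inequality. Let $\varphi$ be a $C^2$ function with $\nabla\varphi\ne0$ in an open set $U$, and let $X:=\nabla\varphi/|\nabla\varphi|$. Let $D\subset U$ be an open sublevel set of $\varphi$ such that $A:=(D\cap\Omega)\setminus E\Subset U$. Then
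\begin{equation}\label{eq:cal}
\Per_\Omega(E\cup A)-\Per_\Omega(E)\le\int_A\dv X+\int_{TA}X\cdot\nn .
\end{equation}
Indeed, by the divergence theorem the right side is the difference of the fluxes of $X$ through the two reduced boundaries in $\Omega$. The flux density is at most $1$, and it equals $1$ on the new part of the boundary. The same proof works if $\varphi$ is $C^1$ up to the wall and smooth in $\Omega$, with $\nabla X$ integrable.

On $\dO$ we set $c_\varphi:=X\cdot\nn$. Where $|c_\varphi|<1$, we let $\kappa_\varphi:=\dv_\dO(\nabla^\dO\varphi/|\nabla^\dO\varphi|)$.

\begin{lem}\label{lem:touch}
Let $\varphi$ be $C^2$ near $x\in K^0$, with $\nabla\varphi(x)\ne0$ and $\dv X(x)<-\Lambda$. If $x\in\dO$, assume also that
\[
|c_\varphi(x)-\beta|<\min\{p,q\}\qquad\text{and}\qquad c_\varphi(x)-\beta+\tau\kappa_\varphi(x)<0 .
\]
Then the restriction of $\varphi$ to $K^0$ does not have a local minimum at $x$.
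\end{lem}

\begin{proof}
Note that $\min\{p,q\}\le1-|\beta|$, so $\kappa_\varphi(x)$ is defined. Suppose that $x$ is a local minimum. After adding $|y-x|^4$ to $\varphi$, we may assume that the minimum is strict. Choose a small ball $U$ around $x$ in which the strict inequalities of the statement persist, with $U\Subset\Omega$ if $x\in\Omega$.

For small $\delta>0$ the set $D:=U\cap\{\varphi<\varphi(x)+\delta\}$ satisfies $D\cap K^0\Subset U$. Put $D':=D\cap\dO$ and $A:=(D\cap\Omega)\setminus E$, so that $TA=D'\setminus TE$. Calibration in $\dO$ gives
\[
\Per_\dO(F\cup D')-\Per_\dO(F)\le\int_{D'\setminus F}\kappa_\varphi .
\]
Compare $(E,F)$ with $(E\cup A,F\cup D')$. By \eqref{eq:wall}, \eqref{eq:min} and \eqref{eq:cal},
\begin{align*}
0\le{}&\int_A(\dv X+\Lambda)+\int_{D'\setminus(TE\cup F)}(c_\varphi-\beta+\tau\kappa_\varphi)\\
&+\int_{(D'\cap TE)\setminus F}(\tau\kappa_\varphi-p)+\int_{(D'\cap F)\setminus TE}(c_\varphi-\beta-q).
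\end{align*}
All four integrands are negative; for the third, $\tau\kappa_\varphi<\beta-c_\varphi<p$. Since $x\in D\cap K^0$, one of the sets $A$ and $D'\setminus F$ has positive measure. This is a contradiction.
\end{proof}

\subsection{Scales larger than $\tau$}

\begin{prop}[Improvement of flatness]\label{prop:improve}
There are $0<\delta_0\le\rho<\frac14$ and $C$ with the following property. Let $x\in K\cap\dO$, and let the pair be $\eps$-flat in $B_r(x)$ in the direction $\nu$, where
\[
\eps\le\delta_0,\qquad r\le\delta_0\eps,\qquad\tau\le\delta_0r .
\]
Then it is $\rho^{1/2}\eps$-flat in $B_{\rho r}(x)$ in a direction $\nu'$ with $|\nu'-\nu|\le C\eps$.
\end{prop}

No relation between $\tau/r$ and $\eps$ is required. This is what allows the iteration to reach the scale $\tau$.

\begin{proof}
The number $\rho$ is fixed at the end. We argue by contradiction, with sequences for which $\eps_j$, $r_j/\eps_j$ and $t_j:=\tau_j/r_j$ tend to zero. Rescale to the unit ball, and write points as $(\xi,h)\in\R^n\times\R$ in the basis $e_1,\dots,e_n,\nu$. The line tension becomes $t_j$. The constant $\Lambda$ and the curvature of the wall become $O(r_j)=o(\eps_j)$.

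We use half-relaxed limits \cite{BP}. Let $K^i_\infty$ be the set of subsequential limits of points $(\xi_j,h_j/\eps_j)$ with $(\xi_j,h_j)\in K_j^i$. By \eqref{eq:frame}, $K^0_\infty\cup K^1_\infty=\{\xi_n\ge0\}$. For $\xi\in B^+_{3/4}$ define
\[
w^+(\xi):=\sup\{h:(\xi,h)\in K^1_\infty\},\qquad w^-(\xi):=\inf\{h:(\xi,h)\in K^0_\infty\}.
\]
Then $w^+$ is upper semicontinuous, $w^-$ is lower semicontinuous, $|w^\pm|\le1$, and $w^-(0)\le0\le w^+(0)$. By Proposition \ref{prop:DG}, over compact subsets of $\{\xi_n>0\}$ the set $K_j$ is the graph of a function $u_j$, with $u_j/\eps_j$ bounded in $C^{1,1/2}$. We may assume from the start that $u_j/\eps_j$ converges there. Then
\begin{equation}\label{eq:equal}
w^+=w^-\qquad\text{in }\{\xi_n>0\}.
\end{equation}

\step{1} \emph{A smooth function $P$ cannot touch $w^-$ from below at $\bar\xi$ if $\Delta P(\bar\xi)>0$ and either $\bar\xi_n>0$ or $\partial_nP(\bar\xi)>0$.}

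Suppose that it does. We may assume that the contact is strict. Let $\varphi_j:=h-\eps_jP(\xi)$, and minimize $\varphi_j$ over the intersection of $K^0_j$ with a small closed neighborhood of $(\bar\xi,0)$. Along a subsequence that realizes $w^-(\bar\xi)$, the minimum is at most $o(\eps_j)$. Since $h\ge-\eps_j$ on $K_j^0$, the minimum points $(\xi_j,h_j)$ satisfy $h_j=O(\eps_j)$. Strictness gives $\xi_j\to\bar\xi$. So they are local minima of $\varphi_j$ on $K_j^0$. At these points
\[
\dv\frac{\nabla\varphi_j}{|\nabla\varphi_j|}=-\eps_j\Delta P(\bar\xi)+o(\eps_j)<-\Lambda r_j .
\]
If infinitely many of them lie on the wall, then $\bar\xi_n=0$, and \eqref{eq:frame} gives
\[
c_{\varphi_j}-\beta=-\eps_j\sin\theta_Y\,\partial_nP(\bar\xi)+o(\eps_j),\qquad t_j\kappa_{\varphi_j}=O(t_j\eps_j)=o(\eps_j).
\]
In either case Lemma \ref{lem:touch} is contradicted for large $j$.

\step{2} \emph{The limits agree and solve the Neumann problem.}
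Extend $w^\pm$ evenly in $\xi_n$. We claim that $w^-$ is superharmonic in the viscosity sense. Off $\{\xi_n=0\}$ this is Step 1.

Suppose that $P$ touches $w^-$ from below at a point of $\{\xi_n=0\}$ where $\Delta P>0$. We may replace $P$ by its even part and assume that the contact is strict. For small $\delta>0$, a vertical translate of $P+\delta\xi_n$ touches the restriction of $w^-$ to $\{\xi_n\ge0\}$ from below at a nearby point. If that point lies on $\{\xi_n=0\}$, the derivative $\partial_n$ of this function there is $\delta>0$. This contradicts Step 1 and proves the claim.

By symmetry $w^+$ is subharmonic. Subharmonic and superharmonic functions equal, at every point, the limits of their averages over small balls. So \eqref{eq:equal} implies that $w^+=w^-=:w$ everywhere. The function $w$ is harmonic and even, with $|w|\le1$ and $w(0)=0$.

\step{3} Let $a:=\nabla w(0)$. Then $a_n=0$, $|a|\le C_0$, and $|w-a\cdot\xi|\le C_0|\xi|^2$ for $|\xi|\le\frac12$, where $C_0=C_0(N)$. By the definition of $w^\pm$, for large $j$,
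\[
h\le\eps_j(a\cdot\xi+2C_0\rho^2)\ \text{ on }K^1_j\cap B_\rho,\qquad h\ge\eps_j(a\cdot\xi-2C_0\rho^2)\ \text{ on }K^0_j\cap B_\rho .
\]
Since $a_n=0$, the vector $a$ is orthogonal to $\nn(x)$ and to $e$. Rotating $e$ in the tangent space of the wall, we find a unit vector $\nu_j'=\nu-\eps_ja+O(\eps_j^2)$ with $\nu_j'\cdot\nn(x)=\beta$. The pair is $3C_0\rho\,\eps_j$-flat in $B_\rho$ in the direction $\nu_j'$. If $3C_0\rho\le\rho^{1/2}$, this is the desired contradiction.
\end{proof}

\subsection{The scale $\tau$}

We first introduce coordinates. Near $x\in\dO$, write the wall as the graph of a function $\varpi$ over its tangent space, and let $\pi$ be the orthogonal projection onto that space. For small $r$ set
\[
\Psi_{x,\nu,r}(\xi,z):=x+rY+\varpi(r\pi Y)\,\nn(x),\qquad Y:=\sum_{i=1}^n\xi_ie_i+z\,e .
\]
In this chart the container is $\{\xi_n>0\}$, and the vertical field $\partial_z$ is tangent to the wall. The map $(\Psi_{x,\nu,r}-x)/r$ differs from the linear map $Y$ by $O(r)$ in every $C^k$ norm. Let $Q_s:=B_s^+\times(-s,s)$. Since $Y\cdot\nu=z\sin\theta_Y$, if the pair is $\eps$-flat in $B_r(x)$ and $r\le\eps$, then
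\begin{equation}\label{eq:strip}
K^1\cap Q_{1/4}\subset\{z\le C\eps\},\qquad K^0\cap Q_{1/4}\subset\{z\ge-C\eps\}.
\end{equation}

Suppose that in $Q_s$ we have $F=TE$ and $E=\{z<u(\xi)\}$, with $|u|<s$ and $|\nabla u|\le1$. The stationarity in Lemma \ref{lem:pen} under vertical flows reads
\begin{equation}\label{eq:weak}
\int_{B_s^+}\big(L_P\cdot\nabla\phi+L_z\phi\big)+\frac\tau r\int_{B_s'}\big(L'_P\cdot\nabla'\phi+L'_z\phi\big)=0
\end{equation}
for all $\phi$ vanishing near $\{|\xi|=s\}$. Here $L(\xi,z,P)$ is evaluated at $(\xi,u,\nabla u)$, and $L'$ at $(\xi',u,\nabla'u)$. The function $L'$ is the area integrand in the wall. The function $L$ is the sum of the area integrand, the potential of $g-\lambda$, and a term linear in $P$. The last term comes from writing the wetting energy $\int_{B_s'}h(\xi',u)$ as $-\int_{B_s^+}h_z\,\partial_nu$, up to a constant. For $|P|\le1$, all derivatives of $L$ and $L'$ are bounded, and $L_{PP}$ and $L'_{PP}$ are positive definite, uniformly in $x,\nu,r$ and $\tau$.

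\begin{prop}[Pinning]\label{prop:pin}
There are $\eps_1,c_1,C>0$ with the following property. Let the pair be $\eps$-flat in $B_\tau(x)$ in the direction $\nu$, with $\tau\le\eps\le\eps_1$. Then, in the cylinder $Q_{c_1}$ of the chart $\Psi_{x,\nu,\tau}$, we have $TE=F$ and $E=\{z<u(\xi)\}$, where $u\in C^\infty(B^+_{c_1})$ and $\|u\|_{C^2}\le C\eps^{1/2}$.
\end{prop}

\begin{proof}
We dilate by $1/\tau$. Let $\alpha:=\frac14$. We fix a small $\eta>0$ below, and then take $\eps_1$ much smaller than $\eta$.

\step{1} \emph{The dividing line.}
The set $F$ is a $2$-minimizer. By \eqref{eq:strip} and Proposition \ref{prop:DG}, applied on balls of a small fixed radius, $F=\{z<\psi(\xi')\}$ in $Q_{1/5}$, with $\|\psi\|_{C^{1,1/2}}\le C$ and $\|\psi\|_\infty\le C\eps$. By interpolation, $\|\psi\|_{C^{1,\alpha}}\le\eta$ if $\eps_1$ is small.

\step{2} \emph{A barrier.}
For $\bar\xi\in B'_{1/10}$ let
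\[
b(\xi):=\psi(\bar\xi')+\nabla'\psi(\bar\xi')\cdot(\xi'-\bar\xi')-C_1\eta\,|\xi-\bar\xi|^{1+\alpha}-C_2\eta\,\big(2\xi_n-\xi_n^{1+\alpha}\big).
\]
Fix $C_1$ so large that, for every $C_2\ge0$, we have $b\le\psi$ on $B'_{1/5}$, and $b\le-\eta$ at the points of $B^+_{1/5}$ with $|\xi-\bar\xi|\ge\frac1{20}$.

Let $X$ be the unit normal field of the level sets of $\varphi:=z-b(\xi)$. As long as $|\nabla b|\le1$,
\[
\dv X=-\sum a^{ik}\partial_{ik}b+O(\tau),
\]
where $(a^{ik})$ is uniformly elliptic, with constants depending only on $\beta$ and $N$. The Hessian of $|\xi-\bar\xi|^{1+\alpha}$ is bounded by $C\xi_n^{\alpha-1}$. So we can fix $C_2$, independently of $\eta$, such that $\sum a^{ik}\partial_{ik}b\ge\eta\,\xi_n^{\alpha-1}\ge\eta$. On the wall $X\cdot\nn=\beta+O(\eta)$. If $\eta$ and then $\eps_1$ are small, we conclude that
\[
\dv X<-\Lambda\tau\ \text{ in }\{\xi_n>0\},\qquad X\cdot\nn<\beta+q\ \text{ on }\{\xi_n=0\}.
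\]

By \eqref{eq:strip}, the set $A:=(Q_{1/5}\cap\{z<b\})\setminus E$ stays away from the top, the bottom and the curved side of $Q_{1/5}$. Moreover $TA\subset F\setminus TE$, since $b\le\psi$ on the wall. Compare $(E,F)$ with $(E\cup A,F)$. By \eqref{eq:wall}, \eqref{eq:min} and \eqref{eq:cal},
\[
0\le\int_A(\dv X+\Lambda\tau)+\int_{TA}(X\cdot\nn-\beta-q).
\]
Hence $|A|=0$, that is, $E\supset\{z<b\}$. By symmetry there is a corresponding barrier from above. Choosing $\bar\xi=(\xi',0)$ for each $\xi$, we obtain
\begin{equation}\label{eq:wedge}
\{z<\psi(\xi')-C\eta\,\xi_n\}\subset E\subset\{z<\psi(\xi')+C\eta\,\xi_n\}\qquad\text{in }Q_{1/10}.
\end{equation}
In particular $TE=F$ there.

\step{3} \emph{Smoothness.}
Let $\xi\in B^+_{1/20}$ with $\xi_n>0$. By \eqref{eq:wedge}, in the ball of radius $c\,\xi_n$ around $(\xi,\psi(\xi'))$ the set $E$ satisfies the hypothesis of Proposition \ref{prop:DG}, with flatness $C\eta$. So in $Q_{1/20}$ it is the subgraph of a function $u$ with $|\nabla u|\le C\eta\le1$ and trace $\psi$. This function satisfies \eqref{eq:weak} with $\tau/r=1$.

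In particular $u$ solves a uniformly elliptic quasilinear equation in divergence form, with $C^{1,\alpha}$ Dirichlet data. By the local boundary estimate of \cite{GG,Lieb}, it is bounded in $C^{1,\alpha'}$ on a smaller half-ball, for some $\alpha'>0$. Then \eqref{eq:weak} gives the elliptic equation
\[
\dv'(L'_P)=L'_z-L_P\cdot e_n\qquad\text{on }\{\xi_n=0\}.
\]
A bound for $u$ in $C^{k,\alpha'}$, $k\ge1$, thus gives a bound for $\psi$ in $C^{k+1,\alpha'}$. The estimates for the Dirichlet problem then bound $u$ in $C^{k+1,\alpha'}$. Hence $u$ is smooth, with $\|u\|_{C^4}\le C$ on a fixed half-ball. Interpolation with $\|u\|_\infty\le C\eps$ gives $\|u\|_{C^2}\le C\eps^{1/2}$.
\end{proof}

\section{The limit of vanishing line tension}\label{sec:limit}

\subsection{Uniform estimates}

\begin{thm}[$\eps$-regularity]\label{thm:eps}
There are $\eps_*,r_*,c_*>0$ and constants $C_k$, all independent of $\tau$, with the following property. Let a minimizer of $\Phi_\tau$ be $\eps_*$-flat in $B_r(x_0)$ in the direction $\nu$, with $r\le r_*$ and $\tau\le r_*r$. Then, in the cylinder $Q_{c_*}$ of the chart $\Psi_{x_0,\nu,r}$, we have $TE=F$ and $E=\{z<u(\xi)\}$, where
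\[
\|u\|_{C^k(B^+_{c_*})}\le C_k\qquad\text{for every }k .
\]
\end{thm}

\begin{proof}
We take $\eps:=\eps_*$ small, and then $r_*$ much smaller than $\eps$.

\step{1} \emph{Flatness down to the scale $\tau$.}
Let $x\in K\cap\dO\cap B_{r/2}(x_0)$. The pair is $5\eps$-flat in $B_{r/2}(x)$, in a direction at distance at most $Cr$ from $\nu$. Apply Proposition \ref{prop:improve} at the radii $\rho^kr/2$ as long as $\tau\le\delta_0\rho^kr/2$. Its other two hypotheses are preserved, because the radius decreases faster than the flatness. The process stops at a radius between $\tau$ and $\tau/\delta_0$. So for every $s\in[\tau,r/2]$ the pair is $\omega(s)$-flat in $B_s(x)$ in a direction $\nu_{x,s}$, where
\begin{equation}\label{eq:omega}
\omega(s):=C\eps\,(s/r)^{1/2},\qquad|\nu_{x,s}-\nu_{x,s'}|\le C\omega(s')\ \text{ for }s\le s',\qquad|\nu_{x,s}-\nu|\le C\eps .
\end{equation}
Also $s\le\omega(s)\le\eps_1$. Hence Proposition \ref{prop:pin} applies in $B_\tau(x)$, and $TE=F$ near $x$. Near the points of $\dO\setminus K$ this equality is trivial. So it holds in $B_{r/2}(x_0)$.

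\step{2} \emph{A uniform $C^{1,1/4}$ estimate.}
Any curve in $\dO$ from the complement of $K^0$ to the complement of $K^1$ meets $K$. So $K\cap\dO$ has a point within distance $C\eps r$ of $x_0$. Given $y\in K\cap B_{r/8}(x_0)$, let $x$ be a nearest point of $K\cap\dO$, and set
\[
d:=|y-x|,\qquad s=s(y):=\max\{2d,\tau\}.
\]
Then $x\in B_{r/2}(x_0)$ and $s\le r/2$. We claim that in $B_{cs}(y)$ the set $K$ is a hypersurface, possibly with boundary on the wall, on which the outer normal $\nu_E$ of $E$ satisfies
\begin{equation}\label{eq:normal}
|\nu_E-\nu_{x,s}|+s^{1/4}[\nu_E]_{1/4}\le C\omega(s)^{1/2}\le C\eps^{1/2}(s/r)^{1/4}.
\end{equation}

If $d\le c_2\tau$, for a small fixed $c_2$, this is Proposition \ref{prop:pin}. Otherwise $s\le Cd$. By the flatness in $B_s(x)$ and the remark on curves above,
\[
d=\dist(y,K\cap\dO)\le C\big(\dist(y,\dO)+\omega(s)s\big).
\]
For small $\eps$ this gives $\dist(y,\dO)\ge cs$. Then \eqref{eq:normal} follows from the flatness in $B_s(x)$ and Proposition \ref{prop:DG}.

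Now let $y,y'\in K\cap B_{r/8}(x_0)$, with nearest points $x,x'$. We claim that
\begin{equation}\label{eq:holder}
|\nu_E(y)-\nu|\le C\eps^{1/2},\qquad|\nu_E(y)-\nu_E(y')|\le C\eps^{1/2}\big(|y-y'|/r\big)^{1/4}.
\end{equation}
The first inequality follows from \eqref{eq:omega} and \eqref{eq:normal}. The second follows from \eqref{eq:normal} if $|y-y'|<c\max\{s(y),s(y')\}$. Otherwise choose $\sigma:=C|y-y'|$ larger than $s(y)$, $s(y')$ and $4|x-x'|$. If $\sigma>r/2$, use the first inequality. If $\sigma\le r/2$, the flatness conditions in $B_\sigma(x)$ and $B_\sigma(x')$ both hold in $B_{\sigma/2}(x)$, so that $|\nu_{x,\sigma}-\nu_{x',\sigma}|\le C\omega(\sigma)$. Together with \eqref{eq:omega} and \eqref{eq:normal}, this proves \eqref{eq:holder}.

By \eqref{eq:strip}, each vertical segment of $Q_{1/20}$ starts outside $K^0$ and ends outside $K^1$. By \eqref{eq:holder} it crosses $K$ transversally, always in the same direction, and hence exactly once. So $E$ is the subgraph of a function $u$ with $|\nabla u|\le1$ and $\|u\|_{C^{1,1/4}}\le C$. This function is smooth up to the wall, by Proposition \ref{prop:pin} and interior regularity. It satisfies \eqref{eq:weak} with $t:=\tau/r\le1$.

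\step{3} \emph{Higher derivatives.}
Let $\alpha=\frac14$, and suppose that $u$ is bounded in $C^{k,\alpha}$ on some half-ball, $k\ge1$, uniformly in $\tau$. Let $w$ be a derivative of $u$ of order $k$ in the variables $\xi'$. Differentiate \eqref{eq:weak} accordingly, and in the terms containing $L_z$ and $L_z'$ move one derivative back onto $\phi$. We find that $w$ solves \eqref{eq:lin} with $A=L_{PP}$ and $A'=L'_{PP}$. The data $f,f'$ are smooth functions of $\xi$ and of the derivatives of $u$ of order at most $k$. So the coefficients and the data are bounded in $C^\alpha$.

By Lemma \ref{lem:schauder}, $w$ is bounded in $C^{1,\alpha}$ on any smaller half-ball. Thus the trace of $u$ is bounded in $C^{k+1,\alpha}$. The Schauder estimates for the Dirichlet problem, which do not involve $\tau$, then bound $u$ in $C^{k+1,\alpha}$. The theorem follows by induction, with radii decreasing to $c_*:=\frac1{40}$.
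\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
\step{1} The perimeters of $E_j$ are bounded, so a subsequence converges to a set $E_0$ of volume $v$. By the lower semicontinuity of $\mathcal J$ and Lemma \ref{lem:pen},
\begin{equation}\label{eq:limit}
\mathcal J(E_0)\le\liminf_j\Phi_{\tau_j}(E_j,F_j)\le\mathcal J(E')+\Lambda_0\big||E'|-v\big|
\end{equation}
for every $E'$ whose trace has finite perimeter.

Let $E$ be any set of finite perimeter with $|E|=v$. Choose $f_k\in C^\infty(\overline\Omega;[0,1])$ converging strictly to $\chi_E$ in $BV(\Omega)$, so that the traces converge in $L^1$. For a.e.\ $t$ the set $\{f_k>t\}$ is admissible in \eqref{eq:limit}. By the coarea formula,
\[
\int_0^1\Big(\mathcal J(\{f_k>t\})+\Lambda_0\big|\{f_k>t\}\triangle E\big|\Big)\,dt\to\mathcal J(E).
\]
Hence $\mathcal J(E_0)\le\mathcal J(E)$, and $E_0$ minimizes $\mathcal J$.

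\step{2} Let $y_j\in K^1_j$ converge to $y$. Lemma \ref{lem:dens} gives $|E_j\cap B_s(y_j)|\ge cs^N-C\tau_js^{N-1}$, so $y$ lies in the support of $\chi_{E_0}$. By symmetry, limits of points of $K_j^0$ lie in the support of $\chi_{\Omega\setminus E_0}$.

Let $x\in\dO$ be regular for $E_0$. If $x$ is not on the interface of $E_0$, it follows that a fixed neighborhood of $x$ misses $K^0_j$ or $K^1_j$ for large $j$. There the conclusions are trivial.

Otherwise let $\nu$ be the outer normal of $E_0$ at $x$, so that $\nu\cdot\nn(x)=\beta$. Choose $r\le r_*$ so small that, in $\overline{B_r(x)}$, the supports of $\chi_{E_0}$ and $\chi_{\Omega\setminus E_0}$ satisfy the flatness inclusions with $\eps_*/2$. For large $j$ the pair $(E_j,F_j)$ is then $\eps_*$-flat in $B_r(x)$, and $\tau_j\le r_*r$. Theorem \ref{thm:eps} gives (i) and the smoothness in (ii). The equations \eqref{eq:EL} follow from the stationarity in Lemma \ref{lem:pen}. The graphs are bounded in every $C^k$ and converge in $L^1$, which gives (iii).
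\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take any $\tau_j\to0$ and any minimizers $(E_j,F_j)$. Pass to a subsequence as in Theorem \ref{thm:unif}, and cover $\dO$ by finitely many of the neighborhoods given there. For large $j$ we get $TE_j=F_j$ on all of $\dO$, together with \eqref{eq:EL} and a bound on $\kappa$ independent of $j$. Since the sequence was arbitrary, the same statements hold for all minimizers when $\tau$ is smaller than some $\tau_1$. By \eqref{eq:PhiG}, the problems for $\Phi_\tau$ and $\mathcal G_\tau$ then have the same minimum and the same minimizers.

Let $E$ be any minimizer of $\mathcal J$. Then
\[
\min\mathcal J+\tau_j\Per_\dO(TE_j)\le\min\mathcal G_{\tau_j}\le\min\mathcal J+\tau_j\Per_\dO(TE).
\]
By Theorem \ref{thm:unif}(iii), $\Per_\dO(TE_j)\to\Per_\dO(TE_0)$. So $\Per_\dO(TE_0)\le\Per_\dO(TE)$, that is, $E_0$ attains $\ell$. Taking $E=E_0$ gives the expansion of $\min\mathcal G_\tau$.
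\end{proof}

\end{document}
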